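\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\free}{\C\langle x\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rad}{rad}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Stability of quiver representations and\\ spectra of polynomials in random matrices}
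\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the limiting spectral density of a self-adjoint noncommutative polynomial $p$ of arbitrary degree in independent Wigner matrices.
At every energy $E$ for which $p-E$ is irreducible, we show that the density is analytic, has a square-root edge, or has a cube-root cusp.
If the density is positive at such an energy, we verify there the two hypotheses under which Erd\H{o}s, Kr\"uger, and Nemish proved the optimal local law.
Results of these two kinds were known for quadratic polynomials and for special products.
We also determine the order of the singularity at the origin for every linear matrix in semicircular variables without constant term.
Our proofs regard the solution of the Dyson equation as a scaling of a quiver representation and apply King's criterion to it.
\end{abstract}

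\section{Introduction and our contribution}

A \emph{linear matrix} $A_0+\sum_i A_ix_i$ is the same thing as a representation of the generalized Kronecker quiver.
Iwamasa, Oki, and Soma~\cite{IOS} analyzed such representations, and those of general acyclic quivers, by playing two descriptions of semistability against each other.
One is the existence of well-normalized \emph{scalings}.
The other is \emph{King's criterion}, which they treat as the maximization of a modular function on the lattice of subrepresentations.
In this paper, we apply this idea to a question in random matrix theory: how regular is the spectrum of a polynomial in random matrices?
We describe the problems and our results below.

\subsection{Polynomials in Wigner matrices}

Let $\free$ be the free algebra in self-adjoint variables $x_1,\dots,x_m$, and let $p\in\free$ be self-adjoint and nonconstant.
Substitute independent $N\times N$ Wigner matrices for the variables.
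As $N\to\infty$, the eigenvalue distribution converges to the law of $p(s)$, where $s=(s_1,\dots,s_m)$ is a free semicircular family.
We denote the density of this law by $\rho$.
A \emph{local law} asserts that $\rho$ describes the eigenvalues on all scales above their typical spacing.

Erd\H{o}s, Kr\"uger, and Nemish~\cite{EKN} proved the optimal local law in the bulk under two hypotheses on the Dyson equation of a linearization of $p$.
Hypothesis (M1) says that the solution is bounded, and (M2) says that the linearized equation has a bounded inverse.
They verified these for homogeneous quadratic polynomials and for symmetrized products, and proposed a numerical test for other polynomials.
At the spectral edge, Fronk, Kr\"uger, and Nemish~\cite{FKN} proved square-root growth of $\rho$ for quadratic polynomials, apart from certain reducible ones.
To our knowledge, both questions have remained open in general degree.

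A polynomial is \emph{irreducible} if it is not a product of two nonconstant elements of $\free$.
Our main result says that factorization is the only obstruction in both questions.

\begin{theorem}[informal version of Theorem~\ref{thm:poly} and Corollary~\ref{cor:local}]\label{thm:intro}
Let $E\in\R$ be such that $p-E$ is irreducible.
Near $E$, the density $\rho$ is positive and analytic, vanishes identically, has a square-root edge, or has a cube-root cusp.
In the first case, \textup{(M1)} and \textup{(M2)} hold at $E$.
Hence the optimal bulk local law holds whenever $p-E$ is irreducible throughout the closed bulk.
\end{theorem}

\begin{example}[irreducible leading part]\label{ex:top}
A factorization of $p-E$ induces one of the top-degree homogeneous part of $p$.
If that part is irreducible, the theorem applies at \emph{every} energy.
This covers generic polynomials of each degree in $m\ge2$ variables, and also $x_1^d+x_2^d+q$ for every self-adjoint $q$ of degree less than $d$.
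\end{example}

\begin{example}[reducible energies]\label{ex:reducible}
The hypothesis cannot be dropped.
For $p=x_1^2$, the density is unbounded at $0$.
For $p=(x_1-1)^2$, it is positive but not differentiable at $1$.
On the other hand, Vol\v{c}i\v{c}~\cite{Vol} proved that $p-E$ is reducible for only finitely many $E$, unless $p=h(q)$ for some $q\in\free$ and a univariate $h$ of degree at least two.
\end{example}

We do not classify the behavior of $\rho$ at reducible energies, and we do not prove local laws at edges or cusps.

\subsection{King's criterion in place of flatness}

Theorem~\ref{thm:intro} follows from a statement about Hermitian linear matrices.
Alt, Erd\H{o}s, and Kr\"uger~\cite{AEK} showed that edges and cusps are the only singularities when the map $\Gamma(R)=\sum_{i\ge1}A_iRA_i$ is \emph{flat}, that is, $\Gamma(R)\succeq c\tr(R)I$ for some $c>0$ and all $R\succeq0$.
Linearizations of polynomials have large zero blocks and are typically not flat.
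Our second result replaces flatness by the strict form of King's criterion.

\begin{theorem}[informal version of Theorem~\ref{thm:shape}]
Suppose that $(A_0-EI,A_1,\dots,A_m)$ is a stable representation.
Then the density of $A_0\otimes1+\sum_iA_i\otimes s_i$ has one of the four shapes above near $E$.
\end{theorem}

Flatness forces $\sum_{i\geq1}A_iU$ to be the whole space for each nonzero subspace $U$.
It therefore implies stability at all energies.

\subsection{Harder--Narasimhan filtration and the singularity at the origin}

Without stability, the density may blow up.
For matrices with independent entries and a block variance profile, Kr\"uger and Renfrew~\cite{KR} computed the order of the blow-up at the origin from the zero pattern.
For general coefficients, the distribution near the origin governs the noncommutative rank algorithm of Hoffmann, Mai, and Speicher~\cite{HMS}.
Our third result determines its order from the lattice of maximizers of King's criterion.

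\begin{theorem}[informal version of Theorem~\ref{thm:exponent}]
Let $A_1,\dots,A_m$ be complex matrices of a common size, and let $\ell$ be the Loewy length of the lattice of maximizers.
The mass of the singular values of $\sum_iA_i\otimes s_i$ in $(0,t]$ is of order exactly $t^{2/(\ell+1)}$ if $\ell\ge1$, and vanishes for small $t$ if $\ell=0$.
The number $\ell$ is computable in deterministic polynomial time.
\end{theorem}

\subsection{Our techniques}

\paragraph{Boundedness.}
Let $M$ solve the Dyson equation, and put $P=\Im M$.
Multiplying the coefficients by $P^{-1/2}M$ on the left and by $P^{1/2}$ on the right produces a tuple of the form $(I+\sum_iC_i^2,C_1,\dots,C_m)$ with $\sum_iC_iC_i^*\preceq I$.
Such tuples form a compact set, and we show that all of them are semistable.
A stable representation cannot degenerate to a semistable one that is not isomorphic to it.
So the two scaling matrices are bounded up to a common scalar, and that scalar cancels in $M$.

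\paragraph{Edges and cusps.}
A null vector of the linearized equation yields an endomorphism of the representation, which must be a scalar.
This proves (M2) and reduces the Dyson equation near a singular point to a scalar equation $z=cw^k$.
If $k\ge4$, this equation produces two solutions with positive imaginary part, contradicting uniqueness.

\paragraph{Singularity at the origin.}
Without a constant term, the Dyson equation describes an almost doubly stochastic scaling.
Its defect bounds the blocks that connect different maximizers of King's criterion.
Shrinking $\ell-1$ consecutive blocks requires a large condition number, and this determines the exponent.

\subsection{Related work}

Anderson~\cite{And} proved the local law for the anticommutator.
The Cauchy transform of $p(s)$ is algebraic~\cite{SS}.
Algebraicity confines the irregular behavior to some finite set and gives rational exponents, but it neither locates that set nor restricts the exponents.
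The reduction to a scalar equation near a singular point follows~\cite{AEK}, and the equality argument in Lemma~\ref{lem:kernel} is modeled on Wielandt's argument in Perron--Frobenius theory.
Connections between semicircular linear matrices, noncommutative rank, and capacity were found in~\cite{MSY,HMS,MS}.
The correspondence between irreducible polynomials and irreducible pencils is due to Cohn~\cite{Cohn} and Helton, Klep, and Vol\v{c}i\v{c}~\cite{HKV}; we prove the form that we need.

\subsection{Organization of this paper}

Section~\ref{sec:pre} collects background on quiver representations and the Dyson equation.
Section~\ref{sec:stable} treats stable linear matrices, and Section~\ref{sec:poly} applies the result to polynomials.
Section~\ref{sec:origin} computes the exponent at the origin.

\section{Preliminaries}\label{sec:pre}

We write $\Im M=(M-M^*)/2\mathrm{i}$ and $\C_+=\{z:\Im z>0\}$.
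The trace $\tr$ is not normalized, and $\|\cdot\|_{\mathrm F}$ is the Frobenius norm.

\subsection{Representations of the generalized Kronecker quiver}

A \emph{representation} is a tuple $A=(A_i)$ of $n'\times n$ complex matrices.
A \emph{subrepresentation} is a pair $W=(U,U')$ of subspaces with $A_iU\le U'$ for all $i$.
Put $\sigma(W)=\dim U-\dim U'$, and call $W$ \emph{balanced} if $\sigma(W)=0$.
The function $\sigma$ is modular, so its maximizers are closed under sum and intersection.

Let $n=n'$.
Following King~\cite{King}, we call $A$ \emph{semistable} if $\sigma(W)\le0$ for all $W$, and \emph{stable} if $\sigma(W)<0$ for all $W$ other than $0$ and $A$.
A \emph{homomorphism} from $A$ to $B$ is a pair $(f,g)$ with $gA_i=B_if$ for all $i$.
If $f$ and $g$ are invertible, then $B$ is a \emph{scaling} of $A$.

\begin{lemma}[Schur's lemma]\label{lem:schur}
Let $A$ be stable and $B$ semistable, of the same size.
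Every nonzero homomorphism from $A$ to $B$ is an isomorphism.
Every endomorphism of $A$ is of the form $(cI,cI)$.
\end{lemma}
\begin{proof}
The values of $\sigma$ on the kernel and on the image are nonpositive and sum to zero.
Thus the kernel is balanced, and hence zero.
For an endomorphism $(f,g)$, apply this to $(f-cI,g-cI)$, where $c$ is an eigenvalue of $f$.
\end{proof}

The \emph{slope} of a nonzero $W=(U,U')$ is $\sigma(W)/(\dim U+\dim U')$.
A representation is \emph{slope-stable} if all its proper nonzero subrepresentations have smaller slope.
Refining the Harder--Narasimhan filtration gives a filtration of any representation whose quotients are slope-stable and have nonincreasing slopes.

\begin{theorem}[King~\cite{King}]\label{thm:king}
A slope-stable tuple of $n'\times n$ matrices with $n,n'\geq1$ has a scaling $B$ such that $\sum_iB_i^*B_i=I$ and $\sum_iB_iB_i^*=(n/n')I$.
\end{theorem}

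\subsection{Semicircular variables and the Dyson equation}

Let $l_1,\dots,l_m$ be the creation operators on the full Fock space $\bigoplus_{k\ge0}(\C^m)^{\otimes k}$, so that $l_i^*l_j=\delta_{ij}$.
The operators $s_i=l_i+l_i^*$ form a free semicircular family.
The vacuum state $\tau$ is a faithful trace on the von Neumann algebra they generate, and the Fock space is the $L^2$-space of this trace.
We write $\E=\mathrm{id}\otimes\tau$.

For Hermitian $n\times n$ matrices $A_0,\dots,A_m$, put
\[
L(s)=A_0\otimes1+\sum_{i=1}^mA_i\otimes s_i,\qquad
\Gamma(R)=\sum_{i=1}^mA_iRA_i,\qquad
M(Z)=\E[(L(s)-Z\otimes 1)^{-1}].
\]
Sums over $i$ run from $1$ to $m$ unless stated otherwise.

\begin{theorem}[\cite{Leh,HT,HRS}]\label{thm:dyson}
If $\Im Z\succ0$, then $M(Z)$ is the unique matrix $M$ with $\Im M\succ0$ that satisfies the \emph{Dyson equation}
\begin{equation}\label{eq:dyson}
M^{-1}=A_0-Z-\Gamma(M).
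\end{equation}
\end{theorem}

Let $M$ be any solution of \eqref{eq:dyson}, and put $P=\Im M$.
Multiplying the equation by $M$, and separately taking its imaginary part, we obtain
\begin{gather}
M(A_0-Z)=I+\sum_i(MA_i)^2,\label{eq:square}\\
P=M(\Im Z+\Gamma(P))M^*=M^*(\Im Z+\Gamma(P))M.\label{eq:ward}
\end{gather}
The linearization of \eqref{eq:dyson} is expressed by the operator
\[
\cS_M(R)=R-M\Gamma(R)M.
\]

\begin{lemma}\label{lem:offspec}
If $\Im Z\succeq0$ and $L(s)-Z\otimes1$ is invertible, then $M(Z)$ solves \eqref{eq:dyson} and $\cS_{M(Z)}$ is invertible.
\end{lemma}
\begin{proof}
The function $M(\cdot)$ is holomorphic on a ball around $Z$.
The identity $(A_0-Z-\Gamma(M))M=I$ holds on an open subset of this ball, and hence on all of it.
Its derivative $M'$ in a direction $Y$ satisfies $\cS_M(M')=MYM$, so $\cS_M$ is surjective.
\end{proof}

\section{The Dyson equation of a stable linear matrix}\label{sec:stable}

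In this section, $A=(A_0,\dots,A_m)$ is a tuple of Hermitian $n\times n$ matrices.

\subsection{The solution as a scaling}

Let $\mathcal{C}$ be the compact set of tuples $(I+\sum_iC_i^2,C_1,\dots,C_m)$ of $n\times n$ matrices with $\sum_iC_iC_i^*\preceq I$.

\begin{lemma}\label{lem:compact}
Every tuple in $\mathcal{C}$ is semistable.
\end{lemma}
\begin{proof}
The relations $l_i^*l_j=\delta_{ij}$ give
\[
T:=\Bigl(I+\sum_iC_i^2\Bigr)\otimes1-\sum_iC_i\otimes s_i
=\Bigl(1-\sum_iC_i\otimes l_i^*\Bigr)\Bigl(1-\sum_iC_i\otimes l_i\Bigr).
\]
The right factor is injective, because it preserves the lowest-degree component of a vector.
The operator $\sum_iC_i\otimes l_i^*$ lowers the degree by one, and its squared norm is $\|\sum_iC_iC_i^*\|\le1$.
So the components of a null vector $\xi$ of the left factor satisfy $\|\xi_k\|\le\|\xi_{k+1}\|$ for all $k$.
Since $\sum_k\|\xi_k\|^2<\infty$, we get $\xi=0$.
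Thus $T$ is injective.

For a subrepresentation $(U,U')$, the operator $T$ maps $U\otimes L^2(\tau)$ injectively into $U'\otimes L^2(\tau)$.
Comparing von Neumann dimensions gives $\dim U\le\dim U'$.
\end{proof}

The next lemma is the key step.

\begin{lemma}\label{lem:bounded}
Let $A$ be stable, and let $Z_k\to0$ with $\Im Z_k\succ0$.
A subsequence of $M(Z_k)$ converges to an invertible solution $M$ of \eqref{eq:dyson} for $Z=0$.
Moreover, there are $B\succ0$ and $\beta\ge0$ such that $\Im M=\beta B$ and
\begin{equation}\label{eq:sub}
M\Gamma(B)M^*\preceq B,\qquad M^*\Gamma(B)M\preceq B.
\end{equation}
\end{lemma}
\begin{proof}
Write $M_k=M(Z_k)$ and $P_k=\Im M_k$.
Define
\[
f_k=c_kP_k^{-1/2},\qquad g_k=c_kP_k^{-1/2}M_k,
\]
where $c_k>0$ is chosen so that $\max\{\|f_k\|,\|g_k\|\}=1$.
Put $C_i=g_kA_if_k^{-1}$ for $i\ge1$.
Equation \eqref{eq:ward} gives $\sum_iC_iC_i^*\preceq I$, and \eqref{eq:square} gives $g_k(A_0-Z_k)f_k^{-1}=I+\sum_iC_i^2$.
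Therefore $(f_k,g_k)$ is a homomorphism from $(A_0-Z_k,A_1,\dots,A_m)$ to a tuple $T_k\in\mathcal{C}$.

Pass to a subsequence along which $f_k\to f$, $g_k\to g$, and $T_k\to T\in\mathcal{C}$.
Then $(f,g)$ is a nonzero homomorphism from $A$ to $T$.
By Lemmas~\ref{lem:schur} and~\ref{lem:compact}, both $f$ and $g$ are invertible.
Hence
\[
M_k=f_k^{-1}g_k\to M:=f^{-1}g,\qquad c_k^{-2}P_k=f_k^{-2}\to B:=f^{-2}\succ0.
\]
Since $P_k$ converges, so does $c_k^2$; let $\beta$ be its limit.
To obtain \eqref{eq:sub}, drop $\Im Z_k$ from \eqref{eq:ward}, divide by $c_k^2$, and take the limit.
\end{proof}

\subsection{The kernel of the linearized equation}

\begin{lemma}\label{lem:kernel}
Let $A$ be stable, let $M$ solve \eqref{eq:dyson} for $Z=0$, and let $B\succ0$ satisfy \eqref{eq:sub}.
If $\cS_M$ is singular, then $M=M^*$ and $\ker\cS_M=\C B$.
In particular, $\cS_M$ is invertible for every solution at $Z=0$ with $\Im M\succ0$.
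\end{lemma}
\begin{proof}
The matrix $M^*$ also solves \eqref{eq:dyson} for $Z=0$.
If a subspace $U$ is invariant under $M^*A_1,\dots,M^*A_m$, then it is invariant under $M^*A_0$ by \eqref{eq:square}.
In that case $(U,(M^*)^{-1}U)$ is a balanced subrepresentation, so $U$ is $0$ or $\C^n$.
Thus the matrices $C_i'$ below have no other common invariant subspace.

Let $R\ne0$ satisfy $R=M\Gamma(R)M$, and put
\[
C_i=B^{-1/2}MA_iB^{1/2},\qquad C_i'=B^{-1/2}M^*A_iB^{1/2},\qquad X=B^{-1/2}RB^{-1/2}.
\]
Then $X=\sum_iC_iXC_i'^*$, $\sum_iC_iC_i^*\preceq I$, and $\sum_iC_i'C_i'^*\preceq I$.
We may assume $\|X\|=1$.
Let $V$ be the nonzero subspace of vectors $v$ with $\|Xv\|=\|v\|$.
For a unit vector $v\in V$ and $u=Xv$,
\[
1=\langle u,Xv\rangle=\sum_i\langle C_i^*u,XC_i'^*v\rangle
\le\Bigl(\sum_i\|C_i^*u\|^2\Bigr)^{1/2}\Bigl(\sum_i\|XC_i'^*v\|^2\Bigr)^{1/2}\le1.
\]
Equality forces $C_i'^*v\in V$ and $XC_i'^*v=C_i^*Xv$ for all $i$.
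So $V^\perp$ is invariant under the $C_i'$, and therefore $V=\C^n$.
Hence $X$ is unitary and $XC_i'=C_iX$.

The matrix $Y=B^{1/2}XB^{-1/2}$ now satisfies $YM^*A_i=MA_iY$ for $i\ge1$.
By \eqref{eq:square}, the same holds for $i=0$.
This says that $(Y,M^{-1}YM^*)$ is an endomorphism of $A$.
Lemma~\ref{lem:schur} gives $Y=M^{-1}YM^*=cI$ with $c\ne0$.
Consequently $M=M^*$ and $R=cB$.

For the last assertion, take $B=\Im M$, which satisfies \eqref{eq:sub} by \eqref{eq:ward}.
\end{proof}

\subsection{Edges and cusps}

Fix a nonzero matrix $J\succeq0$ such that $L(s)-zJ\otimes1$ is invertible for all $z\in\C_+$.
One may always take $J=I$; Section~\ref{sec:poly} uses a projection of rank one.
Put
\[
M_z=M(zJ),\qquad \rho(x)=\frac1\pi\lim_{\eta\downarrow0}\Im\tr(JM_{x+\mathrm{i}\eta}).
\]

\begin{theorem}\label{thm:shape}
Let $E\in\R$, and suppose that $(A_0-EJ,A_1,\dots,A_m)$ is stable.
Then $M_z$ extends continuously to a neighborhood of $E$ in $\C_+\cup\R$, and exactly one of the following holds, with $c>0$ and $x\to0$.
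\begin{enumerate}
\item[\textup{(a)}] $\rho(E)>0$, the operator $\cS_{M_E}$ is invertible, and $\rho$ is analytic near $E$.
\item[\textup{(b)}] $\rho$ vanishes near $E$.
\item[\textup{(c)}] $\rho(E+x)=c|x|^{1/2}+O(|x|)$ on one side of $0$, and $\rho(E+x)=0$ on the other.
\item[\textup{(d)}] $\rho(E+x)=c|x|^{1/3}+O(|x|^{2/3})$ on both sides of $0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Replacing $A_0$ by $A_0-EJ$, we may assume $E=0$.
Each $M_z$ is the limit of $M(zJ+\mathrm{i}\eps I)$ as $\eps\downarrow0$.
Hence the conclusion of Lemma~\ref{lem:bounded} also holds for $M_{z_k}$, for any sequence $z_k\to0$ in $\C_+$.
In particular, $M_z$ is bounded near $0$.
Its set of cluster points at $0$ is a nested intersection of compact connected sets, so it is nonempty and connected.
Fix a cluster point $M_0$, with $B$ and $\beta$ as in Lemma~\ref{lem:bounded}.
If $M_0$ is an isolated solution of \eqref{eq:dyson} for $Z=0$, then $M_z\to M_0$.

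Write \eqref{eq:dyson} as $\Delta(M,Z)=0$, where $\Delta(M,Z)=M^{-1}-A_0+Z+\Gamma(M)$.
We have $\Delta(M^*,Z^*)=\Delta(M,Z)^*$.
The derivative of $\Delta$ in $M$ at $M_0$ is
\[
\cD(R)=\Gamma(R)-M_0^{-1}RM_0^{-1}=-M_0^{-1}\cS_{M_0}(R)M_0^{-1}.
\]

\emph{Case 1: $\cS_{M_0}$ is invertible.}
By the implicit function theorem, $M_0$ is isolated and $M_z$ extends holomorphically across $0$.
If $\beta>0$, then $\pi\rho(0)=\beta\tr(JB)>0$, and (a) holds.
If $\beta=0$, then $M_0$ is Hermitian.
By local uniqueness, so is $M_z$ for small real $z$, and (b) holds.

\emph{Case 2: $\cS_{M_0}$ is singular.}
By Lemma~\ref{lem:kernel}, $M_0$ is Hermitian and $\ker\cD=\C B$.
The operator $\cD$ is symmetric for the bilinear form $\tr(R_1R_2)$.
So its image is $\cN=\{R:\tr(BR)=0\}$, which is a complement of $\C B$, and $\cD$ is invertible on $\cN$.

Write $M=M_0+\theta B+R$ with $\theta\in\C$ and $R\in\cN$.
The $\cN$-component of $\Delta(M,Z)=0$ has a unique small solution $R=R(\theta,Z)$.
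It is holomorphic, of order $O(|\theta|^2+\|Z\|)$, and satisfies $R(\bar\theta,Z^*)=R(\theta,Z)^*$.
The remaining equation is
\[
\varphi(\theta,Z):=\tr\bigl(B\,\Delta(M_0+\theta B+R(\theta,Z),Z)\bigr)=0.
\]
The function $\varphi(\theta,0)$ has real Taylor coefficients and is $O(\theta^2)$.
The derivative of $\varphi$ at $(0,0)$ in a direction $Y$ of the variable $Z$ is $\tr(BY)$.

We claim that $\varphi(\cdot,0)$ is not identically zero.
Otherwise $\theta\mapsto M_0+\theta B+R(\theta,0)$ is a curve of solutions for $Z=0$.
Its tangent vectors are nonzero null vectors of the corresponding operators $\cS_M$.
For $\theta=\mathrm{i}y$ with small $y>0$, the imaginary part is $yB+O(y^2)\succ0$, contradicting Lemma~\ref{lem:kernel}.
Thus $\varphi(\theta,0)=a\theta^k+O(\theta^{k+1})$ with real $a\ne0$ and $k\ge2$.
It follows that $M_0$ is isolated and $M_z\to M_0$.

Let $Y$ be $I$ or $J$, and put $b=\tr(BY)>0$.
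The equation $\varphi(\theta,zY)=0$ determines $z=-(a/b)\theta^k(1+O(\theta))$, with real Taylor coefficients.
After a change of coordinate $w=\theta+O(\theta^2)$ with real coefficients, the solutions for $Z=zY$ near $M_0$ are given by
\begin{equation}\label{eq:normal}
z=-(a/b)w^k,\qquad M=M_0+wB+O(w^2).
\end{equation}
Here $M$ is holomorphic in $w$ and Hermitian for real $w$.
Therefore
\begin{equation}\label{eq:imag}
\Im M=(\Im w)(B+O(|w|)).
\end{equation}

First take $Y=I$ and $z=\mathrm{i}\eta$ with small $\eta>0$.
By \eqref{eq:imag} and the uniqueness in Theorem~\ref{thm:dyson}, at most one root $w$ of \eqref{eq:normal} lies in $\C_+$.
The $k$ roots are equally spaced on a circle and none is real, so at least $\lfloor k/2\rfloor$ of them lie in $\C_+$.
Hence $k\le3$.
If $k=3$ and $a<0$, there are roots with arguments $\pi/6$ and $5\pi/6$.
So $k=3$ implies $a>0$.

Now take $Y=J$.
For small $z\in\C_+$, equation \eqref{eq:normal} has exactly one root in $\C_+$ and no real root.
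Since $\Im M_z\succeq0$, this root corresponds to $M_z$.
It extends continuously to real $z=x$, and \eqref{eq:imag} gives $\pi\rho(x)=(\Im w)(b+O(|w|))$.
For $k=2$, the root is real on one side of $0$ and equals $\mathrm{i}|bx/a|^{1/2}$ on the other.
This is (c).
For $k=3$, it has modulus $|bx/a|^{1/3}$ and argument $\pi/3$ or $2\pi/3$.
This is (d).
\end{proof}

\section{Polynomials and the local law}\label{sec:poly}

Let $p\in\free$ be self-adjoint of degree $d\ge1$.

\subsection{Reduction from irreducibility to stability}

We use the standard realization of $p$ by its Hankel form, in which each word of $p$ is a path through a finite-dimensional state space.

\begin{lemma}\label{lem:lin}
There is a linear matrix
\[
L=A_0+\sum_iA_ix_i=\begin{pmatrix}a&b^*\\ b&D\end{pmatrix}
\]
with Hermitian coefficients and a $1\times1$ block $a$, such that
\begin{enumerate}
\item[\textup{(1)}] $D$ is invertible over $\free$ and $p=a-b^*D^{-1}b$;
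\item[\textup{(2)}] $A_1,\dots,A_m$ have no common nonzero null vector.
\end{enumerate}
\end{lemma}
\begin{proof}
For a word $w$, let $\pi(w)$ be its coefficient in $p$, and extend $\pi$ linearly.
On the polynomials without constant term, consider the Hermitian form $\langle u,v\rangle=\pi(u^*v)$.
Its radical contains all words of length at least $d$, so the quotient by the radical is finite-dimensional.
Fix a basis of the quotient.
Let $H$ be the Gram matrix, which is invertible, and let $\beta_i$ be the coordinate vector of $x_i$.

Since $\langle x_iu,v\rangle=\langle u,x_iv\rangle$, left multiplication by $x_i$ induces a matrix $N_i$ with $HN_i$ Hermitian.
All sufficiently long products of the $N_i$ vanish.
Let $a$ be the part of $p$ of degree at most one, and put
\[
b=\sum_iH\beta_ix_i,\qquad D=-H\Bigl(I-\sum_iN_ix_i\Bigr).
\]
Then $D$ is invertible over $\free$.
The coefficient of $w=x_ix_{k_1}\cdots x_{k_r}x_j$ in $-b^*D^{-1}b$ is $\beta_i^*HN_{k_1}\cdots N_{k_r}\beta_j=\pi(w)$.
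This proves (1).

For (2), represent a common null vector by a scalar $c$ and a polynomial $u$ without constant term.
The first row of $A_i$ gives $\pi(x_i(c+u))=0$.
The other rows say that $x_i(c+u)$ lies in the radical.
Together these give $\pi(w(c+u))=0$ for every nonempty word $w$.
Taking $w$ of length $d$ with $\pi(w)\ne0$ yields $c=0$.
Then $u$ lies in the radical, so the vector is zero.
\end{proof}

Fix this $L$, let $n$ be its size, and put $J=\diag(1,0,\dots,0)$.
By the Schur complement formula, $L(s)-zJ\otimes1$ is invertible for $z\in\C_+$, and
\[
\tr(JM_z)=\tau\bigl((p(s)-z)^{-1}\bigr).
\]
Thus the function $\rho$ of Theorem~\ref{thm:shape} is the density of $p(s)$.

The following proof uses the facts that projective modules over $\free$ are free and that the rank of a free module is well defined~\cite{Cohn}.

\begin{lemma}\label{lem:irred}
If $E\in\R$ and $p-E$ is irreducible, then $(A_0-EJ,A_1,\dots,A_m)$ is stable.
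\end{lemma}
\begin{proof}
The case $n=1$ follows from Lemma~\ref{lem:lin}~(2).
Let $n\ge2$, and suppose that the tuple is not stable.
Then there is a subrepresentation $(U,U')$, neither zero nor everything, with $\dim U\ge\dim U'$.
If $U=\C^n$, replace $U$ by a hyperplane.
Enlarging $U'$, we may assume $0<\dim U=\dim U'<n$.
In adapted bases, $L-EJ$ becomes
\[
\begin{pmatrix}L_1&*\\0&L_2\end{pmatrix}
=\begin{pmatrix}I&0\\0&L_2\end{pmatrix}\begin{pmatrix}L_1&*\\0&I\end{pmatrix},
\]
with nonempty square blocks $L_1$ and $L_2$.

By Lemma~\ref{lem:lin}~(1), invertible row and column operations over $\free$ transform $L-EJ$ into $\diag(p-E,I)$.
Hence $\diag(p-E,I)=F_1F_2$, where $F_1$ is invertible if and only if $L_2$ is, and $F_2$ is invertible if and only if $L_1$ is.
The last $n-1$ columns of $F_2$ have a left inverse, namely the last $n-1$ rows of $F_1$.
They therefore form a basis of a direct summand with a free complement of rank one.
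Replacing $(F_1,F_2)$ by $(F_1Q^{-1},QF_2)$ for a suitable invertible $Q$, we may assume that these columns are the last $n-1$ standard vectors.
Then
\[
F_1=\begin{pmatrix}q_1&0\\ *&I\end{pmatrix},\qquad
F_2=\begin{pmatrix}q_2&0\\ *&I\end{pmatrix},\qquad p-E=q_1q_2.
\]
One of $q_1,q_2$ is a nonzero constant.
So one of $L_1,L_2$ is invertible over $\free$.

An invertible linear matrix is a constant invertible matrix times $I-\sum_iK_ix_i$.
Its inverse is a polynomial, so all long products of the $K_i$ vanish.
Its linear coefficients therefore have a common right null vector and a common left null vector.
If $L_1$ is invertible, we obtain a common right null vector of $A_1,\dots,A_m$.
If $L_2$ is invertible, we obtain a common left null vector.
Since the $A_i$ are Hermitian, both contradict Lemma~\ref{lem:lin}~(2).
\end{proof}

\subsection{Verification of the two hypotheses}

For $\mathcal{E}\subseteq\R$, the hypotheses of~\cite{EKN} read
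\[
\textup{(M1)}\ \ \sup_{\Re z\in\mathcal{E},\ \Im z>0}\|M_z\|<\infty,
\qquad
\textup{(M2)}\ \ \sup_{\Re z\in\mathcal{E},\ \Im z>0}\|\cS_{M_z}^{-1}\|<\infty.
\]

\begin{theorem}\label{thm:poly}
If $p-E$ is irreducible, then the law of $p(s)$ has a continuous density $\rho$ near $E$, and one of \textup{(a)--(d)} in Theorem~\ref{thm:shape} holds.
Moreover, \textup{(M1)} and \textup{(M2)} hold on every compact set $\mathcal{E}$ of such energies on which $\rho$ is positive.
\end{theorem}
\begin{proof}
The first assertion follows from Lemma~\ref{lem:irred} and Theorem~\ref{thm:shape}.
For the second, we show that $M_z$ is continuous and $\cS_{M_z}$ is invertible on the compact set $\mathcal{E}+\mathrm{i}[0,\infty]$.
For $\Im z=0$, this is case (a).
For $0<\Im z<\infty$, it is Lemma~\ref{lem:offspec}.

As $\Im z\to\infty$, the Schur complement formula gives $M_z\to M_\infty=0\oplus\widehat M$ uniformly, where $\widehat M=\E[D(s)^{-1}]$.
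If $R=M_\infty\Gamma(R)M_\infty$, then $R=0\oplus\widehat R$, and $\widehat R$ is a null vector of the operator $\cS_{\widehat M}$ associated with the linear matrix $D$.
Since $D(s)$ is invertible, Lemma~\ref{lem:offspec} applied to $D$ at $Z=0$ gives $\widehat R=0$.
\end{proof}

Let $X_1,\dots,X_m$ be independent $N\times N$ Wigner matrices as in~\cite{EKN}.
Their entries are centered and have variance $1/N$, and each moment of the entries of $\sqrt NX_i$ is bounded uniformly.
Put $G(z)=(p(X)-z)^{-1}$ and $g(z)=\tau((p(s)-z)^{-1})$.
For $\kappa>0$, the \emph{$\kappa$-bulk} is $B_\kappa=\{E:\kappa<\rho(E)<1/\kappa\}$.

\begin{theorem}[Erd\H{o}s, Kr\"uger, and Nemish~\cite{EKN}]\label{thm:ekn}
Let $p(0)=1$, and suppose that a nilpotent linearization of $p$ satisfies \textup{(M1)} and \textup{(M2)} on $B_\kappa$.
Let $\gamma,\eps,K>0$.
For all sufficiently large $N$ and each $z$ with $\Re z\in B_\kappa$ and $N^{-1+\gamma}\le\Im z\le1$, with probability at least $1-N^{-K}$,
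\begin{equation}\label{eq:local}
\max_{j,k}|G_{jk}(z)-g(z)\delta_{jk}|\le\frac{N^\eps}{\sqrt{N\Im z}},\qquad
\Bigl|\frac1N\tr G(z)-g(z)\Bigr|\le\frac{N^\eps}{N\Im z}.
\end{equation}
\end{theorem}

The normalization $p(0)=1$ only shifts the energy.
With it, the linearization of Lemma~\ref{lem:lin} has $A_0=\diag(1,-H)$.
Nilpotency in the sense of~\cite{EKN} then means that long products of the matrices $HN_iH^{-1}$ vanish, which they do.

\begin{corollary}\label{cor:local}
If $p-E$ is irreducible for all $E$ in the closure of $B_\kappa$, then the local law \eqref{eq:local} holds on $B_\kappa$.
In particular, if the top-degree part of $p$ is irreducible, it holds for every $\kappa>0$.
\end{corollary}
\begin{proof}
The closure of $B_\kappa$ is compact.
By Theorem~\ref{thm:poly}, $\rho$ is continuous at its points, so $\rho\ge\kappa$ on it.
Apply Theorems~\ref{thm:poly} and~\ref{thm:ekn}.
\end{proof}

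\section{The singularity at the origin}\label{sec:origin}

Let $A=(A_1,\dots,A_m)$ be arbitrary $n'\times n$ matrices, and put $L=\sum_iA_i\otimes s_i$.
Define
\[
\nu(t)=(\tr\otimes\,\tau)\bigl(\mathbf{1}_{(0,t]}(|L|)\bigr).
\]
Let $W^-$ and $W^+$ be the minimum and maximum maximizers of $\sigma$.
The quotient $W^+/W^-$ is square and semistable.
It is the part of slope zero in the Harder--Narasimhan filtration~\cite{IOS}.
The \emph{Loewy length} $\ell$ is the least length of a chain of maximizers
\[
W^-=W_0<W_1<\dots<W_\ell=W^+
\]
in which every $W_j/W_{j-1}$ is a direct sum of stable representations.

\begin{theorem}\label{thm:exponent}
If $\ell=0$, then $\nu(t)=0$ for small $t$.
Otherwise, there are $c,C>0$ such that
\[
c\,t^{2/(\ell+1)}\le\nu(t)\le C\,t^{2/(\ell+1)}
\]
for all small $t>0$.
For Gaussian integer entries, $\ell$ can be computed in deterministic polynomial time.
\end{theorem}

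In the rest of this section, $c$ and $C$ denote positive constants that depend only on $A$.
Call two operator matrices \emph{equivalent} if they differ by left and right multiplication by invertible matrices over the von Neumann algebra of $s$.
By the min-max principle, the functions $\nu$ of equivalent matrices bound each other up to a constant dilation of $t$.

\subsection{Reduction to the semistable case}

\begin{lemma}\label{lem:gap}
If $\sigma(W)<0$ for every nonzero subrepresentation $W$ of $A$, then $L$ is bounded below.
\end{lemma}
\begin{proof}
Take a filtration with slope-stable quotients of nonincreasing slopes.
The first slope is negative, so all are.
A block triangular operator is bounded below if its diagonal blocks are.
We may therefore assume that $A$ is slope-stable with $1\le n<n'$, and that it is scaled as in Theorem~\ref{thm:king}.
Then $\sum_iA_i\otimes l_i$ is an isometry, while $\sum_iA_i\otimes l_i^*$ has norm $\sqrt{n/n'}<1$.
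\end{proof}

The filtration $0\le W^-\le W^+\le A$ makes $L$ block upper triangular, with diagonal blocks $L_1,L_2,L_3$.
Lemma~\ref{lem:gap} applies to $A/W^+$ and to the adjoint of $W^-$.
So $L_3$ has a bounded left inverse and $L_1$ has a bounded right inverse.
Using these inverses to clear the off-diagonal blocks, we find that $L$ is equivalent to $L_1\oplus L_2\oplus L_3$.
The blocks $L_1$ and $L_3$ have no small nonzero singular values.
This settles the case $\ell=0$.

From now on, we assume that $A=W^+/W^-$ is $n\times n$ with $n\geq1$.
By Theorem~\ref{thm:king}, we may also assume that $A$ is block upper triangular with $\ell$ diagonal blocks, each of them doubly stochastic.

\subsection{The defect of the scaling}

Put $\Phi(Y)=\sum_iA_iYA_i^*$ and $\Phi^*(X)=\sum_iA_i^*XA_i$.
Apply Theorem~\ref{thm:dyson} to $\left(\begin{smallmatrix}0&L\\L^*&0\end{smallmatrix}\right)$ at $Z=\mathrm{i}tI$, where $0<t\le1$.
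Since $s$ and $-s$ have the same distribution, the solution is $\diag(\mathrm{i}P,\mathrm{i}Q)$, where $Q=\E[t(L^*L+t^2)^{-1}]$ and
\begin{equation}\label{eq:PQ}
P^{-1}=tI+\Phi(Q),\qquad Q^{-1}=tI+\Phi^*(P).
\end{equation}
Thus the scaling $B_i=P^{1/2}A_iQ^{1/2}$ satisfies
\begin{equation}\label{eq:ds}
\sum_iB_iB_i^*=I-tP,\qquad\sum_iB_i^*B_i=I-tQ.
\end{equation}
Its \emph{defect} is $\eps(t):=t\tr P=t\tr Q$.

\begin{lemma}\label{lem:upper}
We have $\eps(t)\le Ct^{2/(\ell+1)}$ and $\det(PQ)\ge c$.
\end{lemma}
\begin{proof}
For $X,Y\succ0$, let
\[
F_t(X,Y)=t\tr(X+Y)+\tr(X\Phi(Y))-\log\det X-\log\det Y.
\]
Along the curves $(X^{1/2}e^{uK}X^{1/2},Y^{1/2}e^{uK'}Y^{1/2})$ with Hermitian $K$ and $K'$, this function is convex in $u$.
Hence every critical point is a global minimizer.
By \eqref{eq:PQ}, $(P,Q)$ is one.

We claim that $F_0\ge n$.
Write $X=a^*a$ and $Y=bb^*$ with upper triangular $a$ and $b$, so that $\tr(X\Phi(Y))=\sum_i\|aA_ib\|_{\mathrm F}^2$.
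Discarding the off-diagonal blocks of the matrices $aA_ib$ bounds $F_0$ from below by a sum of the analogous functions for the diagonal blocks of $A$.
Each of these has the critical point $(I,I)$, with value equal to the size of the block.
The claim follows.

Put $\delta=t^{2/(\ell+1)}$.
Let $X$ be the scalar $\delta^{(\ell+1)/2-j}$ on the $j$th block, and let $Y=X^{-1}$.
In $\tr(X\Phi(Y))$, block $(j,k)$ of $A$ receives the weight $\delta^{k-j}$.
Therefore
\[
n+2\eps(t)\le F_t(P,Q)\le F_t(X,Y)\le n+C\delta+Ct\delta^{-(\ell-1)/2}=n+2C\delta.
\]
Finally, $-\log\det(PQ)\le F_t(P,Q)\le C$.
\end{proof}

For the lower bound, we encode the lattice of maximizers by a matrix algebra.
Since $A$ is semistable, there are $k\times k$ matrices $T_i$ for which $A(T)=\sum_iA_i\otimes T_i$ is invertible~\cite{IQS}.
For any tuple $B$ with $B(T)$ invertible, let $\cG(B)$ be the family of all $n\times n$ blocks of the matrices $B(T)^{-1}(B_i\otimes I)$.
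Let $\fA$ be the unital algebra generated by $\cG(A)$.

\begin{lemma}\label{lem:algebra}
The map $(U,U')\mapsto U$ is an isomorphism from the lattice of balanced subrepresentations to the lattice of $\fA$-invariant subspaces.
Consequently, $\ell$ is the least integer with $(\rad\fA)^\ell=0$.
\end{lemma}
\begin{proof}
If $(U,U')$ is balanced, then $U'=\sum_iA_iU$ by semistability, and $A(T)$ maps $U\otimes\C^k$ onto $U'\otimes\C^k$.
Hence $U$ is invariant.
Conversely, if $U$ is invariant, then $(\sum_iA_iU)\otimes\C^k\le A(T)(U\otimes\C^k)$.
So $\dim\sum_iA_iU\le\dim U$, and equality holds by semistability.

Under this isomorphism, quotients that are direct sums of stable representations correspond to semisimple subquotients of $\C^n$.
Thus $\ell$ is the Loewy length of the faithful $\fA$-module $\C^n$, which is the nilpotency index of $\rad\fA$.
\end{proof}

\begin{lemma}\label{lem:lower}
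We have $\eps(t)\ge ct^{2/(\ell+1)}$.
\end{lemma}
\begin{proof}
Write $\eps=\eps(t)$.
Let $\Pi$ and $\Pi'$ be the orthogonal projections onto the two subspaces of a balanced subrepresentation of $B$.
Since $\Pi'B_i\Pi=B_i\Pi$, equation \eqref{eq:ds} gives
\[
\sum_i\|\Pi'B_i(I-\Pi)\|_{\mathrm F}^2=\tr(\Pi'(I-tP))-\tr(\Pi(I-tQ))\le\eps.
\]
Transport the chain $W_0<\dots<W_\ell$ to $B$, and split it orthogonally in the source and in the target.
Then $B$ is block upper triangular, and its block diagonal part $B^0$ satisfies $\|B_i-B_i^0\|\le C\sqrt\eps$.

Both tuples are bounded, and Lemma~\ref{lem:upper} gives
\[
|\det B^0(T)|=|\det B(T)|=\det(PQ)^{k/2}|\det A(T)|\ge c.
\]
So $B(T)^{-1}$ and $B^0(T)^{-1}$ are bounded.
It follows that $\cG(B)$ and $\cG(B^0)$ are bounded and differ by $O(\sqrt\eps)$.
Note also that $\cG(B)=Q^{-1/2}\cG(A)Q^{1/2}$, and that $\cG(B^0)$ is the block diagonal part of $\cG(B)$.

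By Lemma~\ref{lem:algebra}, there are $a_1,\dots,a_{\ell-1}\in\rad\fA$ with nonzero product; for $\ell=1$ the empty product is $I$.
Write $a_j=\pi_j(\cG(A))$ with fixed polynomials $\pi_j$.
The radical annihilates semisimple subquotients, so $\pi_j(\cG(B^0))=0$.
Hence
\[
\|Q^{-1/2}a_jQ^{1/2}\|=\|\pi_j(\cG(B))\|\le C\sqrt\eps.
\]
Multiplying these estimates, we obtain
\[
c\le\|a_1\cdots a_{\ell-1}\|\le C\,\|Q\|^{1/2}\|Q^{-1}\|^{1/2}\eps^{(\ell-1)/2}.
\]
We have $\|Q\|\le\eps/t$, and \eqref{eq:PQ} gives $\|Q^{-1}\|\le t+C\eps/t$.
Since $\|Q\|\|Q^{-1}\|\ge1$, it follows that $\eps/t\ge c$ and then that $\|Q^{-1}\|\le C\eps/t$.
Thus $c\le\eps^{(\ell+1)/2}/t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
Put $\alpha=2/(\ell+1)\le1$.
By Lemma~\ref{lem:upper}, $\eps(t)\to0$, so $|L|$ has no atom at $0$ and
\[
\eps(t)=\int_0^\infty\frac{t^2}{t^2+x^2}\,d\nu(x).
\]
Hence $\nu(t)\le2\eps(t)\le Ct^\alpha$.
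Since $\nu\le n$, the bound $\nu(t)\le Ct^\alpha$ holds for all $t>0$.
For $K\ge1$, Lemma~\ref{lem:lower} and integration by parts give
\[
ct^\alpha\le\eps(t)\le\nu(Kt)+t^2\int_{Kt}^\infty x^{-2}\,d\nu(x)\le\nu(Kt)+CK^{\alpha-2}t^\alpha.
\]
A sufficiently large constant $K$ yields the lower bound.

It remains to compute $\ell$.
The maximizers $W^\pm$ can be found in polynomial time by~\cite{IOS}, and the matrices $T_i$ for $W^+/W^-$ by~\cite{IQS}.
Products of at most $n^2$ members of $\cG(A)$ span $\fA$, and a basis can be selected among them greedily.
The radical is the kernel of the form $\tr(ab)$ on $\fA$.
Bases of its powers can again be selected among products of its basis elements.
Lemma~\ref{lem:algebra} then gives $\ell$.
\end{proof}

\end{document}
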